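\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Fu}{F^{\mathrm u}}
\newcommand{\Fs}{F^{\mathrm s}}
\renewcommand{\L}{\mathrm{L}}
\numberwithin{equation}{section}

\begin{document}

\title[The bilinear Hilbert transform on nilpotent groups]{$\L^p$ estimates for the bilinear Hilbert transform on nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $\L^p$ estimates for the bilinear Hilbert transform along any two one-parameter subgroups of a nilpotent Lie group. The bounds depend only on the step and the exponents. The commutative case is the triangular Hilbert transform.
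\end{abstract}
\maketitle

\section{Introduction}
We study a bilinear singular integral along two flows which need not commute. Let a connected nilpotent Lie group act measurably, by measure preserving transformations, on a $\sigma$-finite measure space. For $X,Y$ in its Lie algebra and $0<r<R<\infty$, define
\[
H_{r,R}(f,g)(x):=\int_{r<|t|<R}f(e^{tX}x)\,g(e^{tY}x)\,\frac{dt}{t}.
\]
The first noncommutative example, on the Heisenberg group, is
\[
\int_{r<|t|<R}f(x+t,y,z)\,g(x,y+t,z+xt)\,\frac{dt}{t}.
\]
Our main result is a bound independent of the truncation.\footnote{The notation $\lesssim$ and $O(\cdot)$ hides constants depending on the step $s$ and on any parameters shown as subscripts. The letters $c,C$ denote positive constants depending only on $s$. They may change from line to line.}

\begin{theorem}\label{thm:main}
For every $s\geq1$ there is $p(s)>1$ such that, for groups of step at most $s$,
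\[
\|H_{r,R}(f,g)\|_p\lesssim_{p_1,p_2}\|f\|_{p_1}\|g\|_{p_2}
\]
whenever $2<p_1,p_2<\infty$, $\frac1p=\frac1{p_1}+\frac1{p_2}$ and $p<p(s)$. One may take $p(1)=2$ and $p(2)=4/3$.
\end{theorem}

A Euclidean consequence is a bilinear analogue of the theorem of Ricci and Stein \cite{RS1} on polynomial phases.

\begin{corollary}\label{cor}
Let $P$ be a real polynomial on $\R^3$ of degree less than $s$. The operator
\[
\int_{r<|t|<R}f(x+t,y)\,g(x,y+t)\,e^{iP(x,y,t)}\,\frac{dt}{t}
\]
satisfies the bounds of Theorem \ref{thm:main}, uniformly in the coefficients of $P$.
\end{corollary}

To see this, write $P=\sum_{j=0}^{s-1}P_j(x,y)(x+y+t)^j$. The fields $X=\partial_x$ and $Y=\partial_y+\sum_j(\partial_yP_j)\partial_{\theta_j}$ on $\R^2\times\R^s$ generate a measure preserving action of step at most $s$. Apply Theorem \ref{thm:main} to
\[
f\,e^{i\sum_j\theta_j(x+y)^j}\1_{|\theta|\leq M},\qquad
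g\,e^{-i\sum_j(\theta_j-P_j)(x+y)^j}\1_{|\theta-(P_j)_j|\leq M}
\]
and let $M\to\infty$.

We now reduce Theorem \ref{thm:main} to a model form. By Calder\'on's transference argument \cite{Cal}, it suffices to consider the free nilpotent group $G$ of step $s$ with generators $X,Y$, acting on itself from the left. Let $z:G\to\R$ be the homomorphism with $z(e^{tX})=z(e^{tY})=t$, and let $N$ be its kernel. Write
\[
x=e^{z(x)X}\pi(x)=e^{z(x)Y}\pi'(x),\qquad \pi(x),\pi'(x)\in N.
\]
We think of $\pi(x)$ and $\pi'(x)$ as the $X$-line and the $Y$-line through $x$. Both $(z,\pi)$ and $(z,\pi')$ identify Haar measure on $G$ with that on $\R\times N$. We use the first coordinates for $f$ and the second for $g$, and put $f_w:=f(e^{wX}\cdot)$, $g_w:=g(e^{wY}\cdot)$. From now on all functions are real.

For a dyadic interval $I$, let $h_I$ and $\tilde h_I$ vanish off $I$ and take the values $(1,1,-1,-1)$ and $(-1,1,1,-1)$ on its four quarters. For bounded $F$ on $G$, define operators on $\L^2(N)$ by
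\[
\langle B_I(F)\varphi,\psi\rangle:=\frac1{|I|}\int_{z(x)\in I}F(x)\varphi(\pi x)\psi(\pi'x)\,dx,
\qquad D_I(F):=B_I(h_I(z)F).
\]
Their norms are at most $\|F\|_\infty$. The model form is
\[
\Lambda(F,f,g):=\sum_{2^{n_0}<|I|\leq2^{n_1}}\int_\R\tilde h_I(w)\langle D_I(F)f_w,g_w\rangle\,dw .
\]

\begin{theorem}\label{thm:restricted}
Let $q$ be the exponent in Lemma \ref{lem:single} below. Suppose that $0<\alpha_0<1/q$, $0<\alpha_1,\alpha_2<1/2$ and $\alpha_0+\alpha_1+\alpha_2=1$. If $E_0,E_1,E_2\subseteq G$ have finite measure and $|F|\leq\1_{E_0}$, $|f|\leq\1_{E_1}$, $|g|\leq\1_{E_2}$, then, uniformly in $n_0,n_1$,
\[
|\Lambda(F,f,g)|\lesssim_{(\alpha_i)}|E_0|^{\alpha_0}|E_1|^{\alpha_1}|E_2|^{\alpha_2}.
\]
\end{theorem}

Multilinear interpolation \cite{Th} gives strong bounds in the same open range. Following Petermichl \cite{Pet}, we average them over translated and dilated dyadic grids, using right translations and dilations of $G$. This produces the kernels $\int_r^Rk(t/\lambda)\lambda^{-2}d\lambda$ with $R/r$ a power of two, where $k(t)=\int h_{[0,1)}(z)\tilde h_{[0,1)}(z+t)\,dz$. The function $k$ is odd, bounded and supported in $[-1,1]$, and $\int_0^\infty k=1/8$. So these kernels differ from $(8t)^{-1}\1_{r<|t|<R}$ by $O(1)$ in $\L^1(\R)$. H\"older's inequality handles this difference and the rounding of $R/r$. Theorem \ref{thm:main} follows with $p(s)=q'$.

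We turn to earlier work. For $Y$ a multiple of $X$, the operator is the bilinear Hilbert transform of Lacey and Thiele \cite{LT}. For commuting $X,Y$ it is the triangular Hilbert transform, a problem raised by Demeter and Thiele \cite{DT}. After partial results \cite{KTZ,ZK,DKT}, its boundedness was recently proved at $p_1=p_2=3$ in \cite{OAI} and then in the full H\"older range in \cite{full}. For noncommuting $X,Y$, pairing $H_{r,R}(f,g)$ with a constant leads to a linear singular Radon transform as in \cite{Ch85,RS2}. Norm convergence of the corresponding ergodic averages is known from \cite{BL} and, for flows, \cite{Au}. We know of no earlier bound for the bilinear singular integral along general noncommuting flows which is uniform in the truncation, even in step two.

The proof in \cite{full} writes the form as a trace of three matrices and uses a matrix energy. In the commutative case every $X$-line meets every $Y$-line, whereas for $s\geq2$ the pairs of lines that meet have measure zero. We use only a compactness property of this incidence relation.

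Theorem \ref{thm:restricted} follows from a local estimate on regions called tents, Proposition \ref{prop:tent}. For such localizations of entangled forms see \cite{Ko,Du}. To prove it, we split $F$ into a structured and a uniform part by a variant of the weak regularity lemma \cite{FK}. Regularity lemmas were applied to singular integrals in \cite{Tao,ZK}, where they gave cancellation but not boundedness. Our splitting changes polynomially many times in terms of its precision, and the task is to avoid a polynomial loss. For this we approximate $f$ and $g$ by functions of small rank. On these the operator is a matrix valued martingale, and we lose only an arbitrarily small power of the rank; compare the logarithmic dependence on the dimension in \cite{NPTV}. A Rademacher--Menshov argument sums the pieces. The remaining terms are forms of the original type with much more uniform inputs, and they can be absorbed.

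We do not expect the range of exponents in Theorem \ref{thm:main} to be optimal. Maximal truncations and discrete time are not treated here.

\section{Tents and smoothing}\label{sec:tents}
Let $d$ be the right invariant Carnot metric on $G$, so that $e^{tX}$ and $e^{tY}$ move every point by $|t|$. Balls of radius $r$ have measure proportional to $r^\nu$, where $\nu$ is the homogeneous dimension.

Choose a lattice in $N$ and let $L_0$ be the unit cube in associated Mal'cev coordinates. The right translates $L$ of $L_0$ by the lattice tile $N$. Given a dyadic interval $I=[a,a+r)$, dilate the sets $\bigcup_{0\leq t<1}e^{tX}L$ by $r$ and translate them on the right by $e^{aX}$. We call the resulting sets \emph{boxes}. They tile $\{z\in I\}$, have diameter $O(|I|)$, and have the form $I\times L$ in the coordinates $(z,\pi)$. Their bases $L$ are defined by $O(1)$ polynomial inequalities of degree $O(1)$.

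Fix a constant $A$, sufficiently large in terms of $s$. A \emph{height} is a function $\rho:G\to(0,\infty)$, bounded above and away from zero, with Lipschitz constant at most $A^{-3}$. Such regularized stopping times are familiar from \cite{DS}. A box $I\times L$ lies \emph{above} $\rho$ if $|I|>\inf_{I\times L}\rho$. Let $S_I(\rho)$ be the union of the bases of the boxes over $I$ which lie above $\rho$. If $\hat I$ is the parent of $I$, then $S_I(\rho)\subseteq S_{\hat I}(\rho)$.

The \emph{cells} of $\rho$ are the nonempty sets $I\times(L\cap S_{\hat I}(\rho))$, where $I\times L$ is a box not above $\rho$. They partition $G$. On a cell we have $|I|\leq\rho\leq3|I|$, and the $A|I|$-neighborhoods of the cells have bounded overlap. All this applies also to $A\rho$. Exchanging $X$ and $Y$ gives $Y$-cells. Every notion defined below through cells is understood with $Y$-cells when applied to $g$.

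A \emph{tent} is a pair $\tau=(\rho_+,\rho_-)$ of heights with $\rho_+\geq\rho_-$. Its boxes are those above $\rho_-$ and not above $\rho_+$. We set
\[
\Lambda_\tau(F,f,g):=\sum_I\int\tilde h_I(w)\big\langle D_I(F)\1_{S_I(\rho_-)\setminus S_I(\rho_+)}f_w,g_w\big\rangle\,dw .
\]
This form is additive under insertion of an intermediate height. It depends only on the values of the functions in the \emph{shadow}
\[
\Omega_\tau:=\bigcup_{\rho_+(x)>\rho_-(x)}B(x,A^2\rho_+(x)).
\]
In fact, for any height $\rho\leq\rho_+$, the cells of $\rho$ or $A\rho$ on which the form reads $f$ or $g$ are contained in $\Omega_\tau$, together with their boxes.

We measure uniformity of $F$ by
\[
\|F\|_\rho:=\sup_{I\times L\text{ a cell of }\rho}\|B_I(F)\1_L\|,
\]
where unmarked norms are operator norms on $\L^2$. Let $B^\rho_w(F)$ be the sum of $B_I(F)\1_L$ over the cells with $w\in I$. The summands have disjointly supported inputs and boundedly overlapping outputs, so $\|B_w^\rho(F)\|\lesssim\|F\|_\rho$. If $I'$ is the child of $I$ containing $w$, then $B_{I'}=B_I+h_I(w)D_I$. Hence we have the telescoping identity
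\begin{equation}\label{eq:tel}
\sum_{I\subseteq J}h_I(w)D_I(F)\1_{S_I(\rho)}=\big(B^\rho_w(F)-B_J(F)\big)\1_{S_J(\rho)},\qquad w\in J.
\end{equation}
Integrating it against $\1_J$ and $h_J$ gives
\begin{equation}\label{eq:up}
\|B_J(F)\1_{S_J(\rho)}\|+\|D_J(F)\1_{S_J(\rho)}\|\lesssim\|F\|_\rho .
\end{equation}
In particular, $\|F\|_{\rho'}\lesssim\|F\|_\rho$ if $\rho'\geq\rho$.

On a cell $Q=I\times L$, we regard $f$ as the kernel of an operator from $\L^2(L)$ to $\L^2(I)$. We say that $f$ has \emph{rank at most $r$ at $\rho$} if each of these operators has rank at most $r$. We measure uniformity of $f$ by
\[
[f]_\rho:=\Big(\sum_{Q\text{ a cell of }\rho}\|f\1_Q\|_{\mathrm{op}}^2\Big)^{1/2}\leq\|f\|_2 .
\]
If $\varphi$ has rank at most $r$ at $\rho$, then
\begin{equation}\label{eq:dual}
|\langle f,\varphi\rangle|\leq r^{1/2}[f]_\rho\|\varphi\|_2,
\end{equation}
and for $r=1$ this is sharp. If $\rho\leq\lambda\rho'$ with $\lambda\geq1$, a cell of $\rho$ meets $O(\lambda^\nu)$ cells of $\rho'$, each in a product set. By duality,
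\begin{equation}\label{eq:compare}
[f]_{\rho'}\lesssim\lambda^{\nu/2}[f]_\rho .
\end{equation}

Next we record the effect of curvature. Fix $w$ and identify each $X$-line and each $Y$-line with its point in the \emph{slice} $\{z=w\}$, an isometric copy of $N$. Let $\E_k$ be the conditional expectations onto Christ's dyadic cubes \cite{Ch90} in the slice. These cubes are nested and comparable to balls of radius $2^k$. They have \emph{small boundaries}: the proportion of a cube within distance $2^{k-m}$ of its complement is $O(2^{-cm})$. Slices of boxes have small boundaries too.

Let $w\in I$, $|I|=2^k$ and $m\geq0$. We claim that for $B\in\{B_I(1),D_I(1)\}$,
\begin{equation}\label{eq:smooth}
\begin{aligned}
\|(1-\E_{k-m})B\|+\|B(1-\E_{k-m})\|&\lesssim2^{-cm},\\
\|\E_{k+m}D_I(1)\|+\|D_I(1)\E_{k+m}\|&\lesssim2^{-cm}.
\end{aligned}
\end{equation}
Indeed, $B$ is an average of left translations by $\gamma(t):=e^{-tY}e^{tX}$, $t\in I-w$, with weight $1$ or $h_I(w+t)$. The second line follows from small boundaries and $\int h_I=0$.

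For the first line, rescale to $k=0$. Since $e^{-uX}\gamma(t)e^{uX}=\gamma(u)^{-1}\gamma(t+u)$, the group generated by $\gamma$ is normalized by $e^{\R X}$, and therefore equals $N$. Thus for some $n$ the polynomial map $\gamma(t_1)\gamma(t_2)^{-1}\cdots\gamma(t_{2n-1})\gamma(t_{2n})^{-1}$ is a submersion somewhere. Such a map sends a $C^1$ density supported in a fixed ball to an $\L^1$ function whose $\L^1$ modulus of continuity is $O(|h|^c)$ times the $C^1$ norm \cite{RS2}; see also \cite{Ch85}. Mollifying our sharp cutoffs only decreases $c$. It follows that $\|(1-\E_{-m})(BB^*)^n\|\lesssim2^{-cm}$. Now use $\|VB\|\leq\|V(BB^*)^n\|^{1/2n}$, valid for $\|V\|\leq1$. The same argument applies to $B^*$.

\begin{lemma}\label{lem:single}
There is $q\in[2,\infty)$, depending only on $s$, such that for every box $I\times L$,
\[
\|B_I(F)\1_L\|\lesssim\Big(\frac1{|I\times L|}\int_{I\times L}|F|^q\Big)^{1/q}.
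\]
Moreover, the $n$-th singular value of $B_I(F)\1_L$ is $O(n^{-c}\|F\|_\infty)$.
\end{lemma}
\begin{proof}
Assume $|I|=1$ and put $B=B_I(1)\1_L$. The operator $(\E_{-m-1}-\E_{-m})B$ has norm $O(2^{-cm})$ on $\L^2$ and $O(2^{Cm})$ from $\L^1$ to $\L^\infty$. By interpolation, $B$ maps $\L^r$ to $\L^{r'}$ for some $r<2$. H\"older's inequality gives the first claim with $q'=2/r$.

Since $\E_{-m}B$ has rank $O(2^{Cm})$, \eqref{eq:smooth} bounds $B$ in a Schatten class of even exponent. Schatten norms of even exponent are monotone under pointwise domination of operators \cite[Theorem 2.13]{Si}. This gives the second claim.
\end{proof}

For $s=1$ we can take $r=1$ and $q=2$. For $s=2$ the curve $\gamma$ is a parabola in $N=\R^2$, and the classical $\L^{3/2}\to\L^3$ bound for averages along it gives $q=4$.

\begin{lemma}\label{lem:layer}
Let $\tau$ be a tent with $\rho_+\leq A^2\rho_-$. Then $|\Lambda_\tau(F,f,g)|\lesssim\|F\|_{\rho_-}\|f\|_2\|g\|_2$. If $\|f\|_2,\|g\|_2\leq1$ and $\min([f]_{\rho_-},[g]_{\rho_-})\lesssim\sigma\leq1$, then also $|\Lambda_\tau(F,f,g)|\lesssim\sigma^c\|F\|_\infty$.
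\end{lemma}
\begin{proof}
The boxes of $\tau$ have size comparable to $\rho_-$, so their enlargements have bounded overlap, and each meets $O(1)$ cells of $\rho_-$. The first bound follows from \eqref{eq:up}. For the second, approximate each $D_I(F)\1_L$ by an operator of rank $n$, using Lemma \ref{lem:single}. This gives the bound $O((n^{1/2}\sigma+n^{-c})\|F\|_\infty)$, which we optimize in $n$.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $\rho$ be a height and fix $w$. Let $\E$ be a conditional expectation on the slice whose atoms have diameter $O(2^{-n}\rho)$, where $n\geq0$. Every finite sum
\[
R=\sum_{I\ni w}\pm D_I(1)\1_{S_I(\rho)}
\]
satisfies $\|R\|\lesssim1$ and $\|R(1-\E)\|+\|(1-\E)R\|\lesssim2^{-cn}$. The same holds for $R=B_I(1)\1_L$ if $I\times L$ is a box above $\rho$ and $w\in I$.
\end{lemma}
\begin{proof}
Write $D_k,S_k$ for $D_I(1),S_I(\rho)$ with $w\in I$ and $|I|=2^k$. Put $\Delta_k=\E_{k-1}-\E_k$. Then $R$ is the sum over $a,b\in\Z$ of
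\[
R_{a,b}:=\sum_k\pm\Delta_{k+b}D_k\Delta_{k+a}\1_{S_k}.
\]
Let $S_k'$ be the union of the atoms of $\E_{k+a}$ which meet $S_k$. Its indicator commutes with $\Delta_{k+a}$, and $2^k\leq\rho\lesssim2^{k+|a|}$ on $S_k'\setminus S_k$. Therefore
\[
\sum_k\|\Delta_{k+a}\1_{S_k}\varphi\|_2^2\lesssim(1+|a|)\|\varphi\|_2^2 .
\]
The terms of $R_{a,b}$ have orthogonal ranges, so \eqref{eq:smooth} gives $\|R_{a,b}\|\lesssim2^{-c(|a|+|b|)}$. Hence $\|R\|\lesssim1$.

Now let $\E\varphi=0$, and let $\varphi_i$ be the restriction of $\varphi$ to the atoms of $\E$ on which $2^i\leq\inf\rho<2^{i+1}$. Only atoms crossing the boundary of a set contribute to the integral of $\varphi_i$ over that set. By small boundaries and the Cauchy--Schwarz inequality,
\[
\|\Delta_{k+a}\1_{S_k}\varphi_i\|_2+\|\Delta_{k+b}\varphi_i\|_2\lesssim2^{C(|a|+|b|)-c(n+k-i)}\|\varphi_i\|_2 .
\]
The $k$-th term of $R_{a,b}$ and its adjoint annihilate $\varphi_i$ unless $i\leq k+|a|+|b|+O(1)$. Summing, we find that $R_{a,b}(1-\E)$ and $(1-\E)R_{a,b}$ have norm $O(2^{C(|a|+|b|)-cn})$. Take the minimum of the two bounds and sum in $a,b$.

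For the last assertion, approximate $B_I(1)$ by $\E_{k-m}B_I(1)\E_{k-m}$, with $m$ a small multiple of $n$, and use small boundaries in the same way.
\end{proof}

\section{Functions of small rank}\label{sec:rank}
Let $(C_I)$ be operators on $\L^2(N)$, vanishing except for finitely many lengths $|I|$. We call the family \emph{$b$-admissible below $\rho$} if the following conditions hold for it and, with $Y$-cells, for $(C_I^*)$.
\begin{enumerate}
\item[(i)] For all dyadic $J$ and all $\varphi$, we have $\sum_{I\subseteq J}|I|\|C_I\varphi\|_2^2\leq b^2|J|\|\varphi\|_2^2$.
\item[(ii)] Let $J\times L$ be a cell of $A\rho$ and let $I$ meet $J$. Then $C_I\1_L=0$ unless $I\subseteq J$, and the range of $C_I\1_L$ is supported on lines passing within $A|J|/2$ of the cell.
\item[(iii)] The sum of $|J|^\nu$ over the cells for which one of the operators in (ii) is nonzero is $O(1)$.
\end{enumerate}
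The family defines an operator $T$ on $\L^2(G)$ by $(Tf)_w=\sum_I\tilde h_I(w)C_If_w$, and a form $\langle Tf,g\rangle$.

If $|\Omega_\tau|\leq1$, then the family defining $\Lambda_\tau(F,\cdot,\cdot)$ is $O(\|F\|_{\rho_-})$-admissible below $\rho_+$. Indeed, \eqref{eq:tel} for $\rho_\pm$ and \eqref{eq:up} bound the operator norm of $\sum_{I\subseteq J}h_I(w)C_I$ by $O(\|F\|_{\rho_-})$. Orthogonality of the Haar functions then gives (i) for $C_I$ and for $C_I^*$. Conditions (ii) and (iii) hold because $|I|\leq\rho_+$ on each box of $\tau$.

\begin{lemma}\label{lem:rank}
Let $T$ come from a $b$-admissible family below $\rho$, and let $\kappa,\varepsilon\in(0,1)$. Suppose that $f$ has rank $O(1/\kappa)$ at $A\rho$, and that $\|\1_Lf_w\|_2^2\lesssim\kappa^{-2}|J|^{\nu-1}$ for all cells $J\times L$ of $A\rho$ and all $w\in J$. Then
\[
\|Tf\|_2\lesssim_\varepsilon b\,(\kappa^{-\varepsilon}\|f\|_2+\kappa).
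\]
The same holds for $T^*$, with $Y$-cells.
\end{lemma}
\begin{proof}
We use Musat's interpolation theorem \cite{Mu}. It implies that a martingale $M=(M_k)$ in a finite von Neumann algebra satisfies, for $2<p<\infty$,
\[
\|M\|_p^p\lesssim_p\|M\|_2^2\,\|M\|_{\mathrm{BMO}}^{p-2}.
\]
Here $\|M\|_{\mathrm{BMO}}^2$ is the supremum of the operator norms of the conditional expectations at time $k$ of $|M-M_{k-1}|^2$ and $|(M-M_{k-1})^*|^2$. The inequality does not depend on the normalization of the trace.

Fix a cell $J\times L$. The functions $\1_Lf_w$, $w\in J$, lie in a space $U$ of dimension $O(1/\kappa)$. The function $M(w)=\sum_{I\subseteq J}\tilde h_I(w)C_I|_U$ on $J$ takes finitely many values, so it is a matrix valued dyadic martingale. By (i), its BMO norm is $O(b)$ and its mean squared Hilbert--Schmidt norm is $O(b^2/\kappa)$. Hence $\int_J\|M(w)\|^pdw\lesssim_p b^p\kappa^{-1}|J|$. Splitting according to whether $\|M(w)\|\leq b\kappa^{-\varepsilon}$, we get
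\[
\|T(f\1_{J\times L})\|_2^2\lesssim_p b^2\kappa^{-2\varepsilon}\|f\1_{J\times L}\|_2^2+b^2\kappa^{\varepsilon(p-2)-3}|J|^\nu .
\]
Take $p=2+5/\varepsilon$ and sum over the cells, using (ii) and (iii).
\end{proof}

For the rest of this section, fix heights $\rho_0\geq\dots\geq\rho_K$, $K\geq2$, lying between the two heights of a tent $\tau$ with $|\Omega_\tau|\leq1$. A \emph{refined cell of order $j$} is an intersection of cells of $A\rho_0,\dots,A\rho_j$ with positive measure. A cell $J\times L$ of $A\rho_j$ meets $O(1)$ cells of each earlier height, and their intervals contain $J$. Thus its refined cells have interval $J$, and their bases are determined by the signs of $O(K)$ polynomials of bounded degree. By Warren's bound \cite{Wa}, the number of sign patterns, and hence of these refined cells, is $O(K^{\dim N})$.

\begin{lemma}\label{lem:approx}
Let $f$ be supported in $\Omega_\tau$, let $|f|\leq H$ with $H\geq1$, and let $0<\eta\lesssim(KH)^{-C}$ with $C$ sufficiently large. There are functions $0=f_{-1},f_0,\dots,f_K,f_{K+1}=f$, bounded by $O(\eta^{-3})$, such that for $0\leq j\leq K$ the function $f_j$ has rank $O(\eta^{-3})$ at $A\rho_j$ and $[f-f_j]_{\rho_j}\lesssim\eta$. For every increasing sequence $(j_i)$ we have
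\begin{equation}\label{eq:var}
\sum_i\|f_{j_{i+1}}-f_{j_i}\|_2^2\leq\|f\|_2^2 .
\end{equation}
\end{lemma}
\begin{proof}
For a refined cell $Q=J\times L$, consider the positive operator $\Gamma_Q=|J|^{-1}\int_Jf_w\otimes f_w\,dw$ on $\L^2(L)$. Let $\hat\Gamma_Q$ be its part with eigenvalues larger than $\eta^2|L|$. This has rank at most $H^2\eta^{-2}$, and its kernel is bounded by $H^2$.

If $Q$ has order $j$ and lies in the refined cells $Q_0,\dots,Q_j=Q$ of orders $0,\dots,j$, define on $\L^2(L)$, for $w\in J$,
\[
W_j:=\frac1{\eta^2|L|}\sum_{i\leq j}\1_L\hat\Gamma_{Q_i}\1_L,\qquad(f_j)_w:=W_j(1+W_j)^{-1}f_w .
\]
The bound for the rank follows. The kernel of $W_j$ is at most $(K+1)H^2\eta^{-2}|L|^{-1}$ in absolute value, so $|f_j|\leq(K+1)H^3\eta^{-2}$. Since $\Gamma_Q\leq\eta^2|L|(1+W_j)$, we have
\[
\|(f-f_j)\1_Q\|_{\mathrm{op}}^2=|J|\,\|(1+W_j)^{-1}\Gamma_Q(1+W_j)^{-1}\|\leq\eta^2|Q|.
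\]
The cells meeting $\Omega_\tau$ have total measure $O(1)$ by the Vitali covering lemma. Hence $[f-f_j]_{A\rho_j}\lesssim\eta$, and \eqref{eq:compare} gives the same at $\rho_j$.

If $\Gamma\geq0$ on $\L^2(L)$ and $L$ is partitioned into sets $L_i$, the Cauchy--Schwarz inequality gives $|L|^{-1}\Gamma\leq\sum_i|L_i|^{-1}\1_{L_i}\Gamma\1_{L_i}$. So for fixed $w$ the block diagonal operators $W_j$ increase with $j$. The positive contractions $1-(1+W_j)^{-1}$ then increase as well. Their increments $V$ satisfy $V^2\leq V$, which proves \eqref{eq:var}.
\end{proof}

We approximate $g$ in the same way, and write $f_{i,j}=f_j-f_i$ and $g_{i,j}=g_j-g_i$ for $i<j$. By \eqref{eq:compare},
\begin{equation}\label{eq:incr}
[f_{i,j}]_{\rho_l}+[g_{i,j}]_{\rho_l}\lesssim\eta\qquad\text{if }0\leq l\leq i.
\end{equation}

\begin{lemma}\label{lem:RM}
Let $\Lambda_1,\dots,\Lambda_K$ be bilinear forms. Suppose that for all $i<j$ and $i'<j'$,
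\begin{align}
|\Lambda_l(f_{i,j},g_{i',j'})|&\leq e\qquad\text{if }l\leq\max(i,i'),\label{eq:RM1}\\
\Big|\sum_{l>\min(j,j')}\Lambda_l(f_{i,j},g_{i',j'})\Big|&\leq\lambda\|f_{i,j}\|_2\|g_{i',j'}\|_2+e.\label{eq:RM2}
\end{align}
Then
\[
\Big|\sum_l\Lambda_l(f,g)-\sum_l\Lambda_l(f_{l-1,l},g_{l-1,l})\Big|\lesssim\lambda\log K\,\|f\|_2\|g\|_2+K^2e .
\]
\end{lemma}
\begin{proof}
Expand $f$ and $g$ into their consecutive increments. Partition the off-diagonal pairs of indices into products of sibling dyadic intervals. This leaves $O(K)$ pairs of the forms
\[
(f_{i,j},g_{j,k}),\qquad(f_{j,k},g_{i,j}),\qquad(f_{j-1,j},g_{j-1,j}).
\]
For the first two forms the hypotheses cover every $l$, and for the third every $l\neq j$. There are $O(\log K)$ dyadic lengths. For each, the sum of the products of norms is at most $\|f\|_2\|g\|_2$ by \eqref{eq:var}.
\end{proof}

If the coefficient $F$ changes at each height $\rho_j$, the telescoping identity gives (i) only with a loss of a power of $K$. The next lemma removes this loss by compressing with projections, in the spirit of Cuculescu \cite{Cu}.

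\begin{lemma}\label{lem:compress}
Let $0<\delta<1$, and let $\|F_j\|_{\rho_j}\lesssim\delta$ and $|F_j|\lesssim\delta^{-2}$ for $1\leq j\leq K$. Put $\Lambda_j=\Lambda_{(\rho_{j-1},\rho_j)}(F_j,\cdot,\cdot)$. There are bilinear forms $\tilde\Lambda_j$ with the following properties.
\begin{enumerate}
\item[(a)] For $j\geq0$, the form $\sum_{l>j}\tilde\Lambda_l$ comes from an $O(\delta\log^2K)$-admissible family below $\rho_j$.
\item[(b)] Let $0<\sigma\leq1$, $\|f\|_2,\|g\|_2\leq1$ and $|f|,|g|\lesssim\sigma^{-3}$. If
\[
\min([f]_{\rho_j},[g]_{\rho_j})\lesssim\sigma\quad\text{or}\quad\max([f]_{\rho_{j-1}},[g]_{\rho_{j-1}})\lesssim\sigma,
\]
then $|\Lambda_j(f,g)-\tilde\Lambda_j(f,g)|\lesssim(K/\delta)^C\sigma^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $\rho_{-1}=\rho_0$ and $F_0=F_{K+1}=0$. A \emph{block of order $j$} is an operator $B_I(F_j)\1_L$ or $B_I(F_{j+1})\1_L$, where $I\times L$ is the intersection of a cell of $\rho_j$ with a cell of $\rho_{j-1}$. Blocks have norm $O(\delta)$. We truncate them by deleting the singular values below $\delta/K$. By Lemma \ref{lem:single}, truncated blocks have rank $O((K/\delta)^C)$.

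Let $Q$ be a refined cell of order $j$. For each $i\leq j$, take the $O(1)$ blocks of order $i$ whose set $I\times L$ meets the cell of $A\rho_i$ containing $Q$. Restrict their remaining right singular vectors to the base of $Q$, and let $P_j$ act on that base as the orthogonal projection onto their span. Define $P_j'$ likewise, using $Y$-cells and left singular vectors, with $L$ replaced by the set of $Y$-lines meeting $I\times L$.

For each $w$ we obtain increasing sequences of projections $P_j(w)$, $P_j'(w)$ on $\L^2(N)$. A truncated block $\hat B$ of order at most $j$ with $w\in I$ satisfies $\hat B=\hat BP_j=P_j'\hat B$. The functions $P_jf$ and $P_j'g$ have rank $O((K/\delta)^C)$ at $A\rho_j$. We define
\[
\tilde\Lambda_j(f,g):=\Lambda_j\big((1-P_{j-1})f,(1-P'_{j-1})g\big).
\]

To prove (a), put $D_{I,l}=D_I(F_l)\1_{S_I(\rho_l)\setminus S_I(\rho_{l-1})}$ and
\[
C_I=\sum_{l>j}(1-P'_{l-1}(w))D_{I,l}(1-P_{l-1}(w)),\qquad w\in I.
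\]
The cells of $A\rho_{l-1}$ which interact with $D_{I,l}$ have intervals containing $I$. So $D_{I,l}P_{l-1}$, $P'_{l-1}D_{I,l}$ and $C_I$ do not depend on $w\in I$. Conditions (ii) and (iii) hold because the projections act within the cells of $A\rho_j$.

For (i), we use the Rademacher--Menshov inequality
\begin{equation}\label{eq:max}
\big\|\max_l|P_l\varphi|\big\|_2+\big\|\max_l|P'_l\varphi|\big\|_2\lesssim\log K\,\|\varphi\|_2 .
\end{equation}
Fix $J$ and $\varphi$, and put $\varphi_l=(1-P_{l-1}(w))\varphi$. Each box belongs to at most one of the tents $(\rho_{l-1},\rho_l)$. So for fixed $I$ the functions $D_{I,l}\varphi_l$ have boundedly overlapping supports. By duality and \eqref{eq:max}, and then by orthogonality of the Haar functions,
\[
\sum_{I\subseteq J}|I|\|C_I\varphi\|_2^2\lesssim\log^2K\sum_l\int_J\Big\|\sum_{I\subseteq J}h_I(w)D_{I,l}\varphi_l\Big\|_2^2dw .
\]
By \eqref{eq:tel}, the operator in the last norm is $M_l+M_l'$, where
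\begin{align*}
M_l&=\big(B_w^{\rho_l}(F_l)-B_w^{\rho_{l-1}}(F_l)\big)\1_{S_J(\rho_{l-1})},\\
M_l'&=\big(B_w^{\rho_l}(F_l)-B_J(F_l)\big)\1_{S_J(\rho_l)\setminus S_J(\rho_{l-1})}.
\end{align*}
The first is a signed sum of blocks of orders $l-1$ and $l$ with boundedly overlapping inputs and outputs. Truncating them gives
\[
\|M_l\varphi_l\|_2\lesssim\delta\|(P_l-P_{l-1})\varphi\|_2+\delta K^{-1}\|\varphi\|_2 .
\]
The operators $M_l'$ have norm $O(\delta)$, disjointly supported inputs and boundedly overlapping outputs. Hence \eqref{eq:max} gives $\sum_l\|M_l'\varphi_l\|_2^2\lesssim\delta^2\log^2K\,\|\varphi\|_2^2$. This proves (i) for $C_I$. Every property used is symmetric under taking adjoints, so (i) holds for $C_I^*$ as well.

To prove (b), let $T$ be the operator of $\Lambda_j$ and write $P=P_{j-1}$, $P'=P'_{j-1}$. The projections do not increase the slice norms in Lemma \ref{lem:rank}. That lemma, with $\kappa=(\delta/K)^C\sigma^3$ and $\varepsilon=1/6$, gives
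\[
\|TPf\|_2\lesssim(K/\delta)^C\sigma^{-1/2}\|Pf\|_2+\sigma^3 .
\]
Also $\|Pf\|_2\lesssim(K/\delta)^C[f]_{\rho_{j-1}}$, by \eqref{eq:dual} applied to $\langle f,Pf\rangle$. The same bounds hold for $T^*P'g$ and $P'g$. Now
\[
\Lambda_j(f,g)-\tilde\Lambda_j(f,g)=\langle TPf,(1-P')g\rangle+\langle f,T^*P'g\rangle .
\]
This settles the second alternative in (b).

If only $[f]_{\rho_j}\lesssim\sigma$, the first term is estimated as before. For the second, consider a cell of $\rho_j$. Only intervals of length $\gtrsim\rho_j$ contribute to $T^*$ there, so as $w$ varies, $T^*$ acts there by one of $O(1)$ fixed operators. These read their input on $O(1)$ $Y$-cells of $A\rho_{j-1}$. Thus $T^*P'g$ has rank $O((K/\delta)^C)$ at $\rho_j$, and \eqref{eq:dual} applies. The case $[g]_{\rho_j}\lesssim\sigma$ is symmetric.
\end{proof}

\section{Decomposition of the coefficient}\label{sec:coeff}

\begin{lemma}\label{lem:coeff}
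Let $\tau=(\rho_+,\rho_-)$ be a tent with $|\Omega_\tau|\leq1$. Let $0<\delta,\kappa\leq1/2$ and $|F|\leq\delta^{-1/2}$. There are heights $\rho_+=\rho_0\geq\dots\geq\rho_K\geq\rho_-$ with $2\leq K\lesssim\delta^{-C}\log(1/\kappa)$, and decompositions $F=\Fu_j+\Fs_j$ for $1\leq j\leq K$, such that the following hold with $\tau_j=(\rho_{j-1},\rho_j)$.
\begin{enumerate}
\item[(a)] The shadow of $(\rho_K,\rho_-)$ has measure at most $\kappa$.
\item[(b)] $\|\Fu_j\|_{\rho_j}\lesssim\delta$ and $|\Fu_j|\lesssim\delta^{-2}$.
\item[(c)] If $\|f\|_2,\|g\|_2\leq1$ and $\min([f]_{\rho_j},[g]_{\rho_j})\lesssim\sigma\leq1$, then $|\Lambda_{\tau_j}(\Fs_j,f,g)|\lesssim\delta^{-2}\sigma^c$.
\item[(d)] $|\Lambda_{\tau_j}(\Fs_j,f,g)|\lesssim(\|F\|_{\rho_-}+\delta)\|f\|_2\|g\|_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Choice of the structured parts.}
In this proof a \emph{cube} $R$ of size $\ell(R)=2^k$ is the intersection of a Christ cube of $G$ at scale $2^k$ with a slab $\{z\in I\}$, $|I|=2^k$. Cubes are nested, and a ball of radius $2^k$ meets $O(1)$ cubes of size $2^k$. The points within $2^{-m}\ell(R)$ of both $R$ and its complement have measure $O(2^{-cm}\ell(R)^\nu)$.

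A \emph{datum} consists of functions $u,v$ from $N$ to a Euclidean space of any finite dimension, with $|u|,|v|\leq1/\delta$, and positive semidefinite matrices $\Gamma,\Gamma'$ of Hilbert--Schmidt norm at most $\delta^{-2}$. On $G$ we write $u,v$ for $u\circ\pi$, $v\circ\pi'$. Let $\theta$ be a sufficiently high fixed power of $\delta$, and put
\begin{align*}
\mathcal J_R&:=\int_R\big(|F-u\cdot v|^2+\delta|u|^2+\delta|v|^2\big),\\
\mathcal E_R&:=\mathcal J_R+\theta\int_R\big(|u\otimes u-\Gamma|^2+|v\otimes v-\Gamma'|^2\big).
\end{align*}
We assign data to cubes from the top down, starting with nearly minimizing data at a size larger than $A\sup\rho_+$. A cube $R$ inherits the datum of its parent if this brings $\mathcal E_R$ within $\theta^3\ell(R)^\nu$ of its infimum. Otherwise we call $R$ \emph{new} and choose a datum within half this distance of the infimum. Since $\mathcal E$ is additive, telescoping gives
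\begin{equation}\label{eq:pack}
\sum_{R\subseteq R_0,\ R\text{ new}}\ell(R)^\nu\lesssim\theta^{-4}\ell(R_0)^\nu .
\end{equation}

For every cube $R\subseteq\{z\in I\}$ with $\ell(R)=|I|$, the assigned datum satisfies
\begin{align}
\Big|\int_R(u\otimes u-\Gamma)\Big|+\Big|\int_R(v\otimes v-\Gamma')\Big|&\lesssim\theta\,\ell(R)^\nu,\label{eq:gram}\\
\|B_I((F-u\cdot v)\1_R)\|&\lesssim\delta.\label{eq:rem}
\end{align}
The first bound follows by comparing $\Gamma,\Gamma'$ with the means over $R$.

For the second, rescale to $\ell(R)=1$. Replacing $u$ or $v$ by zero where its length exceeds $1/\delta$ does not increase $\mathcal J_R$. So $\mathcal J_R$ is within $O(\theta\delta^{-4})$ of its infimum over all bounded $u,v$. Let $\|\varphi\|_2,\|\psi\|_2\leq1$. By Lemma \ref{lem:single}, the points where $|\varphi|$ or $|\psi|$ exceeds $H=\delta^{-2q}$ contribute $O(\delta)$ to $\int_R(F-u\cdot v)\varphi\psi$. We may therefore assume $|\varphi|,|\psi|\leq H$. Appending the coordinates $\sqrt a\varphi$, $\sqrt a\psi$ to $u,v$ yields
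\[
2a\int_R(F-u\cdot v)\varphi\psi\leq a^2H^2+2a\delta+O(\theta\delta^{-4}).
\]
The choice $a=\delta H^{-2}$ proves \eqref{eq:rem}.

\emph{Choice of the heights.}
Let $n$ be a sufficiently large fixed multiple of $\log(1/\delta)$, rounded to an integer. For $y\in G$ and dyadic $r$, call $(y,r)$ \emph{regular} if all cubes which meet $B(y,Ar)$ and have size in $[2^{-3n}r,r]$ carry the same datum. Otherwise this ball meets a new cube of such a size, or crosses the boundary of a larger cube which is new or of the top size. By \eqref{eq:pack} and small boundaries, for any $x_0$ and $r_0\leq\sup\rho_+$,
\begin{equation}\label{eq:irreg}
\sum_{r\leq r_0}\Big|\bigcup\big\{B(y,A^4r):y\in B(x_0,r_0),\ (y,r)\text{ not regular}\big\}\Big|\lesssim\delta^{-C}r_0^\nu .
\end{equation}

Put $\hat\rho_0=\rho_+$. Let $\hat\rho_j(x)$ be the supremum of $0$ and the numbers $Ar-A^{-3}d(x,y)$, taken over the nonregular pairs with $\rho_-(y)<Ar\leq\hat\rho_{j-1}(y)/2$. Then $\hat\rho_j$ is $A^{-3}$-Lipschitz and $\hat\rho_j\leq\hat\rho_{j-1}/2$. Set $\rho_j=\max(\hat\rho_j,\rho_-)$. By construction,
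\begin{equation}\label{eq:regular}
(y,r)\text{ is regular whenever }\rho_j(y)<Ar\leq\rho_{j-1}(y)/2 .
\end{equation}

If $\hat\rho_K(x)>0$, then for each $j\leq K$ one of the pairs defining $\hat\rho_j$ satisfies $d(x,y)<A^4r$ and $\hat\rho_j(x)/2\leq Ar\leq\hat\rho_{j-1}(x)$. This gives at least $K/3$ distinct values of $r$. Cover $\{\rho_+>\rho_-\}$ by boundedly overlapping balls $B(x_0,\rho_+(x_0))$ centered in it and apply \eqref{eq:irreg}. We obtain
\[
|\{\hat\rho_K>0\}|\lesssim K^{-1}\delta^{-C}|\Omega_\tau|.
\]
The set on the left contains the shadow of $(\rho_K,\rho_-)$. So $O(\delta^{-C})$ steps halve the measure of the shadow. Repeating the construction $O(\log(1/\kappa))$ times gives (a).

On the intersection of a cell $I\times L$ of $\rho_j$ with a cube of size $|I|$, define $\Fs_j=u\cdot v$ using the datum of that cube. Put $\Fu_j=F-\Fs_j$. Then (b) follows from \eqref{eq:rem}. In particular,
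\begin{equation}\label{eq:Fs}
|\Fs_j|\leq\delta^{-2},\qquad\|\Fs_j\|_{\rho_j}\lesssim b:=\|F\|_{\rho_-}+\delta .
\end{equation}

\emph{Reduction of (c) and (d) to a single datum.}
Let $\rho'=\max(\rho_j,A^{-2}\rho_{j-1})$. Lemma \ref{lem:layer} and \eqref{eq:Fs} give both bounds for the tent $(\rho_{j-1},\rho')$. On the tent $(\rho',\rho_j)$, split $f$ according to the cells $Q=J\times L$ of $\rho'$. For $w\in J$, the corresponding operator is
\[
T_Q(w)=\sum_{I\subseteq J}\tilde h_I(w)D_I(\Fs_j)\1_{S_I(\rho_j)}\1_L .
\]
Suppose it is nonzero. Then the box over $J$ containing $Q$ lies above $\rho_j$. On a ball $B_Q$ of radius $A|J|$ centered in $Q$, we therefore have $\rho_j\leq2|J|$ and $\rho_{j-1}\geq A^2|J|/2$. By \eqref{eq:regular}, all cubes containing some $y\in B_Q$ and of size in $[2^{-3n}\rho_j(y),2|J|]$ carry one datum $(u,v,\Gamma,\Gamma')$. Hence
\[
T_Q(w)=V^*RU\1_L,\qquad U\varphi:=u\varphi,\quad V\psi:=v\psi,
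\]
where $R$ is as in Lemma \ref{lem:linear} for $\rho_j$ and acts componentwise. The balls $B_Q$ have bounded overlap.

\emph{Proof of (c).}
Suppose $[f]_{\rho_j}\lesssim\sigma$. Apply Lemma \ref{lem:linear} with the conditional expectation $\E$ given by the slices of the cells of $2^{-m}\rho_j$. On each such cell, the $\L^2$ norm of $\E U\1_Lf$ is at most $\delta^{-1}$ times the operator norm of $f$ on the cell. By \eqref{eq:compare}, the total contribution is $O(\delta^{-2}(2^{Cm}\sigma+2^{-cm}))$. Now optimize in $m$. If $[g]_{\rho_j}\lesssim\sigma$, use $Y$-cells and insert $\E$ on the other side of $R$.

\emph{Proof of (d).}
It suffices to show $\|T_Q(w)\|\lesssim b$. This time let the atoms of $\E$ be the maximal Christ cubes of the slice whose scale is at most $2^{-n}\inf\rho_j$, the infimum taken over the cube.

Let $Z$ be an atom of scale $r$ meeting $\frac12B_Q$. The set $\bigcup_{0\leq t\leq r}e^{tX}Z$ has small boundary in $G$, because projection along $X$-lines is locally H\"older continuous. Approximate this set by cubes of size comparable to $2^{-n}r$ and use \eqref{eq:gram}. Since $u$ is constant on $X$-lines and $n$ is large, the mean of $u\otimes u$ over $Z$ is $\Gamma+O(\theta)$. Likewise, the mean of $v\otimes v$ is $\Gamma'+O(\theta)$.

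Let $M=\E M\E$ be a scalar operator of norm $O(1)$ whose input and output are supported on such atoms. In $\|V^*MU\|^2=\|V^*MUU^*M^*V\|$ we may then replace $UU^*$ by $\Gamma$, with a small error. After taking adjoints we may likewise replace $VV^*$ by $\Gamma'$. This gives
\begin{equation}\label{eq:tensor}
\|V^*MU\|^2=\|\Gamma'^{1/2}\Gamma^{1/2}\|^2\|M\|^2+O(\theta\delta^{-2}).
\end{equation}

Let $J\times L'$ be the box containing $Q$ and put $B=B_J(1)\1_{L'}$. Then $\|B\|\gtrsim1$, while $\|V^*BU\|\lesssim b$ by \eqref{eq:up} and \eqref{eq:Fs}. Lemma \ref{lem:linear} and \eqref{eq:tensor} with $M=\E B\E$ give $\|\Gamma'^{1/2}\Gamma^{1/2}\|\lesssim b$. Now use \eqref{eq:tensor} again, with $M$ the restriction of $\E R\E$ to the atoms meeting $L$. By Lemma \ref{lem:linear},
\[
\|T_Q(w)\|\lesssim b+\theta^{1/2}\delta^{-1}+2^{-cn}\delta^{-2}\lesssim b.\qedhere
\]
\end{proof}

\section{Tent estimate}

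\begin{proposition}\label{prop:tent}
Let $\tau=(\rho_+,\rho_-)$ be a tent with $|\Omega_\tau|\leq1$. If $0<\kappa\leq1/2$, $|F|\leq1/\kappa$ and $|f|,|g|\leq1$, then for every $\varepsilon>0$,
\[
|\Lambda_\tau(F,f,g)|\lesssim_\varepsilon\kappa^{-\varepsilon}\|F\|_{\rho_-}\|f\|_2\|g\|_2+\kappa .
\]
\end{proposition}
\begin{proof}
We use three exponents depending only on $s$. First a small $\beta>0$ is fixed, as specified in Step 2. Then $m$ is chosen sufficiently large, and then $a$.

Fix $n$ and consider the tents with $|\Omega_\tau|\leq1$ and $\sup\rho_+\leq2^n\inf\rho_-$. Let $\bC$ be the least constant for which the following two statements hold for all these tents and all $0<\delta,\sigma\leq1$.
\begin{itemize}
\item If $\|F\|_{\rho_-}\leq\delta$ and $|F|\leq\delta^{-2}$, then
\begin{equation}\label{eq:A}
|\Lambda_\tau(F,f,g)|\leq\bC\big(\delta^{1/2}\|f\|_2\|g\|_2+\delta^a\|f\|_\infty\|g\|_\infty\big).
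\end{equation}
\item If $|F|\leq1$, $\|f\|_2,\|g\|_2\leq1$, $|f|,|g|\leq\sigma^{-3}$ and $\min([f]_{\rho_-},[g]_{\rho_-})\leq\sigma$, then
\begin{equation}\label{eq:B}
|\Lambda_\tau(F,f,g)|\leq\bC\sigma^\beta .
\end{equation}
\end{itemize}
Each such tent splits into $O(n)$ tents as in Lemma \ref{lem:layer}, so $\bC<\infty$ if $\beta$ is small. We will show that $\bC\lesssim1$ independently of $n$. Restricting $f,g$ to the shadow, dilating, and using \eqref{eq:B} with $\sigma=1$, we see that
\begin{equation}\label{eq:crude}
|\Lambda_\tau(F,f,g)|\lesssim\bC\,|\Omega_\tau|\,\|F\|_\infty\|f\|_\infty\|g\|_\infty .
\end{equation}

\emph{Step 1.} We claim that under the hypotheses of the proposition, the tents just described satisfy
\begin{equation}\label{eq:step1}
|\Lambda_\tau(F,f,g)|\lesssim_\varepsilon\kappa^{-\varepsilon}\|F\|_{\rho_-}\|f\|_2\|g\|_2+(1+\bC)\kappa .
\end{equation}
We may assume that $f,g$ are supported in $\Omega_\tau$. Apply Lemma \ref{lem:coeff} with both parameters equal to $\delta:=\kappa^2$, so that $K\lesssim\delta^{-C}$. By \eqref{eq:crude}, the tent $(\rho_K,\rho_-)$ contributes $O(\bC\kappa)$.

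Approximate $f,g$ by Lemma \ref{lem:approx} with $\eta=\delta^m$, and apply Lemma \ref{lem:RM} to $\Lambda_l=\Lambda_{\tau_l}(F,\cdot,\cdot)$. By \eqref{eq:incr} and \eqref{eq:B}, the left side of \eqref{eq:RM1} is $O(\bC\kappa^{-1}\eta^\beta)$. The sum $\sum_{l>j}\Lambda_l$ is the form of the tent $(\rho_j,\rho_K)$. Lemma \ref{lem:rank}, with parameter $\eta^3$ and a sufficiently small exponent, therefore gives \eqref{eq:RM2} with $\lambda\lesssim_\varepsilon\kappa^{-\varepsilon/2}\|F\|_{\rho_-}$ and an additive error $O_\varepsilon(\kappa^{-1}\eta^3)$. For large $m$ we get $K^2e\lesssim_\varepsilon(1+\bC)\kappa$.

It remains to bound the diagonal terms $\Lambda_{\tau_l}(F,f_{l-1,l},g_{l-1,l})$. Split $F=\Fs_l+\Fu_l$. Use Lemma \ref{lem:coeff}(d) for the first part and \eqref{eq:A} for the second. By \eqref{eq:var}, the sum over $l$ is at most a constant times
\[
(\|F\|_{\rho_-}+\delta)\|f\|_2\|g\|_2+\bC(\delta^{1/2}+K\delta^a\eta^{-6}).
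\]
For large $a$ this proves \eqref{eq:step1}.

\emph{Step 2.} Let $F,f,g,\sigma$ be as in \eqref{eq:B}, and let $0<\delta_0\leq1/2$. We claim that
\begin{equation}\label{eq:step2}
|\Lambda_\tau(F,f,g)|\lesssim(\delta_0^{-C}+\delta_0^{1/2}\bC)\,\sigma^\beta .
\end{equation}
Restrict $f$ and $g$ to those cells of $\rho_-$ which lie in $\Omega_\tau$. This preserves the form and the hypotheses. Apply Lemma \ref{lem:coeff} with $\delta=\delta_0\sigma^{2\beta}$ and $\kappa=\delta\sigma^6$. Then $K\lesssim_\beta\delta^{-C}$, with an exponent independent of $\beta$.

By \eqref{eq:crude}, the tent $(\rho_K,\rho_-)$ contributes $O(\bC\delta)$. Let $\tilde\Lambda_l$ be the forms of Lemma \ref{lem:compress} for the coefficients $\Fu_l$. By \eqref{eq:compare}, Lemma \ref{lem:coeff}(c) and Lemma \ref{lem:compress}(b),
\[
\Big|\Lambda_\tau(F,f,g)-\sum_l\tilde\Lambda_l(f,g)\Big|\lesssim_\beta\bC\delta+\delta^{-C}\sigma^c .
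\]
Here $c,C$ do not depend on $\beta$. We fix $\beta\leq c/(2C+1)$, so that the last term is at most $\delta_0^{-C}\sigma^\beta$.

Approximate $f,g$ by Lemma \ref{lem:approx} with $\eta=\delta^m$. This is allowed for large $m$, since $\sigma^{-3}\leq\delta^{-3/(2\beta)}$. We apply Lemma \ref{lem:RM} to the forms $\tilde\Lambda_l$. By \eqref{eq:incr}, Lemma \ref{lem:compress}(b) and \eqref{eq:B}, the left side of \eqref{eq:RM1} is
\[
O(\delta^{-C}\eta^{1/2}+\bC\delta^{-2}\eta^\beta).
\]
Lemma \ref{lem:compress}(a) and Lemma \ref{lem:rank}, with parameter $\eta^3$ and exponent $1/(12m)$, give \eqref{eq:RM2} with $\lambda\lesssim\delta^{3/4}\log^2K$ and an additive error $O(\eta^3)$. For large $m$, the right side in the conclusion of Lemma \ref{lem:RM} is thus $O((1+\bC)\delta^{1/2})$.

The diagonal increments satisfy the second alternative of Lemma \ref{lem:compress}(b) with $\eta$ in place of $\sigma$. So in these terms we may replace $\tilde\Lambda_l$ by $\Lambda_{\tau_l}(\Fu_l,\cdot,\cdot)$, at a total cost $O(\delta)$. By \eqref{eq:A} and \eqref{eq:var}, their sum is then at most a constant times
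\[
\bC(\delta^{1/2}+K\delta^a\eta^{-6})\lesssim\bC\delta^{1/2}
\]
for large $a$. Since $\delta^{1/2}=\delta_0^{1/2}\sigma^\beta$, this proves \eqref{eq:step2}.

\emph{Step 3.} Given the hypotheses of \eqref{eq:A}, normalize $f,g$ in $\L^\infty$ and apply \eqref{eq:step1} with $\kappa=\delta_0\delta^a$ and $\varepsilon=1/(2a)$. This shows that \eqref{eq:A} holds with constant $O(\delta_0^{-1}+\delta_0\bC)$. Together with \eqref{eq:step2}, minimality of $\bC$ gives
\[
\bC\lesssim\delta_0^{-C}+\delta_0^{1/2}\bC .
\]
The implicit constant is independent of $n$ and $\delta_0$. Taking $\delta_0$ small yields $\bC\lesssim1$. The proposition now follows from \eqref{eq:step1}.
\end{proof}

\section{Completing the proof of Theorem \ref{thm:restricted}}

\begin{proof}[Proof of Theorem \ref{thm:restricted}]
We may assume that each $E_i$ has positive measure. Let $\mathcal M$ be the uncentered Hardy--Littlewood maximal operator on $G$. For $j\in\Z$ put
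\[
O_j:=\Big\{\mathcal M\Big(\sum_{i=0}^2|E_i|^{-1}\1_{E_i}\Big)>2^j\Big\},\qquad
\rho_j:=\min\big(2^{n_1},\max(2^{n_0},A^{-3}d(\cdot,G\setminus O_j))\big).
\]
Then $|O_j|\lesssim2^{-j}$. The heights $\rho_j$ decrease in $j$ and equal $2^{n_0}$ for large $j$. On any compact set they equal $2^{n_1}$ for sufficiently negative $j$. By dominated convergence,
\[
\Lambda(F,f,g)=\sum_{j\in\Z}\Lambda_{\tau_j}(F,f,g),\qquad\tau_j:=(\rho_j,\rho_{j+1}).
\]

Fix $j$ and write $d_i=\min(1,2^j|E_i|)$. The shadow of $\tau_j$ lies in $O_j$. We restrict $f$ and $g$ to it, so that $\|f\|_2^2\lesssim2^{-j}d_1$ and $\|g\|_2^2\lesssim2^{-j}d_2$. We also restrict $F$ to the cells of $\rho_{j+1}$ which meet a box of $\tau_j$. Each such cell $I\times L$ lies within $O(|I|)$ of $G\setminus O_{j+1}$. The density of $E_0$ in its box is therefore $O(d_0)$, and Lemma \ref{lem:single} gives $\|F\|_{\rho_{j+1}}\lesssim d_0^{1/q}$.

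Apply a dyadic dilation which multiplies measures by a factor comparable to $2^j$ and brings $|O_j|$ below one. Proposition \ref{prop:tent} with $\kappa=d_0d_1d_2/2$ then yields
\[
|\Lambda_{\tau_j}(F,f,g)|\lesssim_\varepsilon2^{-j}d_0^{1/q-\varepsilon}d_1^{1/2-\varepsilon}d_2^{1/2-\varepsilon}.
\]
Choose $\varepsilon$ so small that $\alpha_0<1/q-\varepsilon$ and $\alpha_1,\alpha_2<1/2-\varepsilon$. Since $\alpha_1+\alpha_2=1-\alpha_0$, we conclude that
\[
|\Lambda(F,f,g)|\lesssim_\varepsilon|E_1|^{\alpha_1}|E_2|^{\alpha_2}\sum_{j\in\Z}2^{-j\alpha_0}\min(1,2^j|E_0|)^{1/q-\varepsilon}
\lesssim_{(\alpha_i)}|E_0|^{\alpha_0}|E_1|^{\alpha_1}|E_2|^{\alpha_2}.\qedhere
\]
\end{proof}

\end{document}
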